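\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\od}{{\rm o}}
\newcommand{\dg}{{\rm d}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\begin{document}

\title[Exponentially Local Automorphic Equivalence]{Exponentially Local Automorphic Equivalence\\ within Gapped Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
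Along a path of short-range Hamiltonians with a uniform spectral gap, the ground states of a quantum spin system are related by a flow of automorphisms. The known generators of this flow decay only almost exponentially, because the filter function in Hastings' formula cannot have exponential tails. We construct an exact flow generated by an exponentially decaying interaction, which answers a question of De Roeck and Sch\"utz. The result holds in every dimension and for every isolated part of the spectrum, whatever its width and multiplicity. The decay rate is a numerical multiple of $\min(a,\gamma/v)$, where $a$ is the decay rate of the Hamiltonian, $\gamma$ the gap and $v$ the Lieb-Robinson velocity, and this order is optimal. For infinite systems with a gap only in the bulk, we give a necessary and sufficient condition for the flow to transport a given path of ground states. Weak-$*$ continuity is not sufficient: a single exponentially decaying interaction on $\bZ^2$ has a continuous path of uniformly gapped ground states that leads from a product state to a state with topological order.
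\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The classification of quantum matter at zero temperature rests on two descriptions of a gapped phase \cite{CGW}. In the first, two ground states are in the same phase if their Hamiltonians can be joined by a path
\begin{equation}\label{Hs}
H_\Lambda(s)=\sum_{X\subset\Lambda}\Phi(X,s),\qquad 0\le s\le 1,
\end{equation}
along which the gap stays open. In the second, one state is obtained from the other by evolving for a finite time with a local generator. The passage from the first description to the second is Hastings' quasi-adiabatic continuation \cite{H04,HW}, see also \cite{Os,H10}. Bachmann, Michalakis, Nachtergaele and Sims turned it into a theorem about infinite systems \cite[Theorem 5.5]{BMNS}: if $\Phi(s)$ decays exponentially and the gap is uniform, then the sets of limiting ground states are related by automorphisms $\alpha_s$, called the spectral flow, which are generated by an interaction $\Psi(s)$.

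Some locality is lost in this passage. The interaction $\Psi$ of \cite{BMNS} decays like $\exp(-cr/\ln^2r)$, even if $\Phi$ has finite range. It is obtained by averaging the time-evolved perturbation against a filter function with compactly supported Fourier transform, and such a function cannot decay exponentially. The subsequent theory has accordingly been developed for stretched exponential or slower decay \cite{NSY,MO,KS,Na,TW,BTW}. De Roeck and Sch\"utz \cite{DS} asked whether an exponentially local unitary spectral flow exists, or whether there is a fundamental obstruction. They constructed one in an example that reduces to a few-particle problem. For general local perturbations they found exponentially local transformations of eigenvectors, which are not unitary. Bachmann, Du, Fraas and Wessel \cite{BDFW} used Gaussian filters to obtain an exponentially local flow that transports the ground states approximately. For chains with finite-range interactions, De Roeck, Fraas and Carvalho \cite{DFC} proved that every pure gapped ground state is connected to a product state by an exponentially local evolution. Their method is specific to one dimension and does not follow a path of Hamiltonians.

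We show that there is no obstruction. Our main result is Theorem \ref{thm:main}. It says that, in the setting of \cite[Theorem 5.5]{BMNS}, the ground states are transported exactly by a flow whose generator decays exponentially, at the rate
\begin{equation}\label{mu}
\mu=\frac1{400}\min\Big(a,\frac\gamma v\Big).
\end{equation}
Here $a$ is the decay rate of $\Phi$, $\gamma$ is the gap and $v$ is the Lieb-Robinson velocity. No assumption is made on the width, the multiplicity or the position of the isolated part of the spectrum, and the flow has the symmetries of the Hamiltonians. Only the numerical factor in \eqref{mu} can be improved (Proposition \ref{prop:optimal}).

A few words on the method are in order. To transport a spectral projection $P$, only the part of the generator that is off-diagonal with respect to $P$ matters. A Gaussian filter gives an operator supported within distance $r$ of the perturbation whose off-diagonal part is correct up to $e^{-cr}$, as in \cite{HW,BDFW}. These operators do not converge as $r\to\infty$: the difference of two of them has a small off-diagonal part, but its norm is not small. We would like to discard the diagonal part of the difference, without access to the nonlocal operator $P$. Our basic observation is that an operator whose Bohr frequencies lie in an interval shorter than $\gamma$ is the \emph{orthogonal} sum of its diagonal and off-diagonal parts. Cutting off its large singular values therefore makes it small and leaves a small off-diagonal part unchanged. The cutoff does not enlarge supports, and we apply it band by band on dyadic length scales. The resulting generator depends nonlinearly on the perturbation, which is why the restriction on filter functions does not apply to it. The cutoff itself is the familiar device for lifting an element of a quotient $C^*$-algebra without increasing its norm \cite{Ped}. Spectral cutoffs of Gaussian-filtered operators were also used in Hastings' proof of the area law \cite{H07}.

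One would also like to assume a gap only for the infinite system. Moon and Ogata \cite{MO}, and Becker, Teufel and Wesle \cite{BTW}, proved automorphic equivalence in that setting under the additional hypothesis that the ground states are differentiable in $s$, with bounds on the derivative. In Theorem \ref{thm:bulk} we obtain an exponentially local flow under a weaker condition, which is also necessary: on a ball of radius $R$, the states at parameters within $e^{-\mu R}$ of each other should not become perfectly distinguishable as $R\to\infty$. Theorem \ref{thm:example} shows that the statement becomes false if this condition is replaced by weak-$*$ continuity.

Section \ref{sec:band} contains the observation on narrow frequency bands, for a general self-adjoint operator. In Section \ref{sec:local} we construct the generator belonging to a single local perturbation, and in Section \ref{sec:flow} we assemble these generators into an interaction. Section \ref{sec:limit} treats the thermodynamic limit, the main theorem and the optimality of the rate. The two results on a gap in the bulk are proved in Section \ref{sec:bulk}.

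\section{Truncation of operators with a narrow band of frequencies}\label{sec:band}

Throughout the paper $\gamma>0$ is fixed. In this section no lattice structure is needed.

\begin{assumption}\label{ass:gap}
$H$ is a self-adjoint operator whose spectrum is a union $\Sigma_1\cup\Sigma_2$ with $\dist(\Sigma_1,\Sigma_2)\ge\gamma$, and $P$ is its spectral projection for $\Sigma_1$. We then call $P$ \emph{$\gamma$-isolated}.
\end{assumption}

For bounded $A$ and $f\in L^1(\bR)$ we write
\[
\tau_t(A)=e^{itH}Ae^{-itH},\qquad \tau_f(A)=\int f(t)\tau_t(A)\,dt,\qquad \hat f(\xi)=\int f(t)e^{it\xi}\,dt .
\]
With $\Theta=2P-1$, the diagonal and off-diagonal parts of $A$ are
\[
A^\dg=\tfrac12(A+\Theta A\Theta),\qquad A^\od=\tfrac12(A-\Theta A\Theta).
\]
The map $A\mapsto A^\od$ is a contraction that commutes with $\tau_t$, and $[A,P]=[A^\od,P]$.

We say that $A$ \emph{has frequencies in} a compact interval $I$ if, for every closed $S\subset\bR$, it maps the spectral subspace of $H$ for $S$ into the one for $S+I$. Then $A^\dg$ and $A^\od$ have frequencies in $I$, and $A^*$ has frequencies in $-I$. The intervals add when operators are multiplied. If $\hat f$ is supported in $I$, then $\tau_f(A)$ has frequencies in $I$. These are standard facts about spectral subspaces \cite[Section 3.2.3]{BR}. Taking $S=\Sigma_1$ and $S=\Sigma_2$ gives
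\begin{equation}\label{low}
A^\od=0\quad\text{if $A$ has frequencies in some } I\subset(-\gamma,\gamma).
\end{equation}

Fix a real, odd function $g\in C_c^\infty(\bR)$ with $g(x)=x$ for $|x|\le1$, and put $g_\epsilon(x)=\epsilon g(x/\epsilon)$ for $\epsilon>0$. For a bounded operator $N$ define $G_\epsilon(N)$ by
\[
g_\epsilon\begin{pmatrix}0&N\\N^*&0\end{pmatrix}=\begin{pmatrix}0&G_\epsilon(N)\\G_\epsilon(N)^*&0\end{pmatrix}.
\]
Approximating $g_\epsilon$ by odd polynomials shows that $G_\epsilon(N)$ is a norm limit of linear combinations of the operators $N(N^*N)^k$. Thus it belongs to every $C^*$-algebra containing $N$, and $G_\epsilon$ commutes with $*$-homomorphisms. Also $G_\epsilon(N^*)=G_\epsilon(N)^*$.

\begin{lemma}\label{lem:key}
\begin{enumerate}
\item There is a constant $C$, depending only on $g$, such that $\|G_\epsilon(N)\|\le C\epsilon$ and $\|G_\epsilon(N)-G_\epsilon(N')\|\le C\|N-N'\|$ for all $N$, $N'$ and $\epsilon$.
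\item If $N$ has frequencies in an interval of length less than $\gamma$, and $\|N^\od\|\le\epsilon$, then $G_\epsilon(N)^\od=N^\od$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first bound is clear. For the second, write $g_\epsilon(x)=\frac{\epsilon}{2\pi}\int\hat g(t)e^{-itx/\epsilon}dt$ and use $\|e^{iA}-e^{iB}\|\le\|A-B\|$ for self-adjoint $A,B$.

(2) Let $I$ be the interval. The products $(N^\dg)^*N^\od$ and $N^\dg(N^\od)^*$ have frequencies in $I-I\subset(-\gamma,\gamma)$, so they commute with $\Theta$ by \eqref{low}. They also anticommute with $\Theta$. Hence they vanish, as do their adjoints, and
\[
N(N^*N)^k=N^\dg\big((N^\dg)^*N^\dg\big)^k+N^\od\big((N^\od)^*N^\od\big)^k .
\]
The first term is diagonal and the second is off-diagonal. It follows that $G_\epsilon(N)^\od=G_\epsilon(N^\od)$. This equals $N^\od$ because $g_\epsilon(x)=x$ for $|x|\le\epsilon$.
\end{proof}

We shall use two filters. Let $w$ be a real, even Schwartz function such that $\hat w=1$ on $[-\gamma/4,\gamma/4]$ and $\hat w$ is supported in $[-\gamma/3,\gamma/3]$. Given $v>0$, define for $r\ge1$ the Gaussian probability density
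\[
\phi_r(t)=\sqrt{\frac{\gamma v}{4\pi r}}\;e^{-\gamma vt^2/4r},\qquad \hat\phi_r(\xi)=e^{-r\xi^2/\gamma v}.
\]
For $f=w$ or $f=\phi_r$ put
\begin{equation}\label{D}
D_f(V)=\int dt\,f(t)\int_0^t du\,\tau_u(V).
\end{equation}
We abbreviate $D=D_w$. This is Hastings' generator in the form used in \cite[Proposition 2.4]{BMNS}.

\begin{lemma}\label{lem:gauss}
There is a constant $C$, depending only on $\gamma$, $v$ and $w$, such that for all $r\ge1$
\begin{gather}
\|\phi_r-w*\phi_r\|_1+\int_{|t|\ge r/2v}(1+|t|)\phi_r(t)\,dt\le Cr\,e^{-\gamma r/16v},\label{gauss1}\\
\big\|\big(D_{\phi_r}(V)-D(V)\big)^\od\big\|\le Cr\,e^{-\gamma r/16v}\|V\|.\label{gauss2}
\end{gather}
\end{lemma}

\begin{proof}
The $L^1$ norm of a function is at most a constant times the Sobolev $H^1$ norm of its Fourier transform. The transform $(1-\hat w)\hat\phi_r$ vanishes for $|\xi|\le\gamma/4$. For $|\xi|\ge\gamma/4$ we have $\hat\phi_r(\xi)\le Ce^{-\gamma r/16v}e^{-\xi^2/\gamma v}$, and a derivative costs a factor $Cr|\xi|$. This bounds the first term in \eqref{gauss1}. The second term is a Gaussian tail.

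The function $c(t)=\int_0^t\tau_u(V)du$ satisfies $c(t)+\tau_t(c(t'))=c(t+t')=c(t')+\tau_{t'}(c(t))$. Integration against $\phi_r(t)w(t')$ gives
\[
D_{\phi_r}(V)-D(V)=\tau_w(D_{\phi_r}(V))-\tau_{\phi_r}(D(V)).
\]
By \eqref{low}, the maps $\tau_w$ and $\tau_{w*\phi_r}$ take values in the diagonal operators. The off-diagonal part of the right side is therefore that of $-\tau_{\phi_r-w*\phi_r}(D(V))$, and \eqref{gauss2} follows from \eqref{gauss1}.
\end{proof}

\section{Local perturbations}\label{sec:local}

\subsection{The class of models}

We work in the framework of \cite[Sections 4 and 5]{BMNS}. Let $(\Gamma,d)$ be a countable metric space whose closed balls satisfy $|b_r(x)|\le\kappa(1+r)^\nu$. For $X\subset\Gamma$ put $X_r=\{y\in\Gamma: d(y,X)\le r\}$. Let $F:[0,\infty)\to(0,\infty)$ be non-increasing, with
\[
\|F\|=\sup_x\sum_yF(d(x,y))<\infty,\qquad \sum_zF(d(x,z))F(d(z,y))\le C_FF(d(x,y)),
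\]
and with $\inf_re^{\epsilon r}F(r)>0$ for every $\epsilon>0$. On $\bZ^\nu$ one may take $F(r)=(1+r)^{-\nu-1}$. For $b\ge0$, the function $F_b(r)=e^{-br}F(r)$ satisfies the two displayed inequalities with the same constants.

Each site carries a finite-dimensional Hilbert space. We denote by $\cA_X$ the algebra of observables in $X$, by $\cA_{\rm loc}$ the local algebra and by $\cA_\Gamma$ its completion. For an interaction $\Phi(X,s)=\Phi(X,s)^*\in\cA_X$, $s\in[0,1]$, let
\[
\|\Phi\|_b=\sup_{x,y}\frac1{F_b(d(x,y))}\sum_{X\ni x,y}\sup_s\|\Phi(X,s)\|.
\]
We use the Lieb-Robinson bound \cite{LR} in the following form \cite[Theorem 4.6]{BMNS}. If $\Phi$ is a continuous time-dependent interaction with $\|\Phi\|_b<\infty$, and $\beta$ is its Heisenberg evolution in a finite volume over a time interval of length $T$, then
\begin{equation}\label{LRgen}
\|[\beta(A),B]\|\le C\|A\|\|B\|\,e^{2C_F\|\Phi\|_bT}\sum_{x\in X,\,y\in Y}F_b(d(x,y)),\qquad A\in\cA_X,\ B\in\cA_Y,
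\end{equation}
with $C$ depending only on $F$. Let $\tau^{\Lambda,s}_t$ be the dynamics generated by \eqref{Hs} at fixed $s$.

\begin{assumption}\label{ass:phi}
Each $\Phi(X,s)$ is continuously differentiable in $s$, and $\|\Phi\|_a+\|\Phi'\|_a<\infty$ for some $a>0$. The numbers $v>0$ and $C_{\rm LR}$ are such that
\[
\|[\tau_t^{\Lambda,s}(A),B]\|\le C_{\rm LR}\|A\|\|B\|e^{av|t|}\sum_{x\in X,\,y\in Y}F_a(d(x,y))
\]
for all finite $\Lambda$, all $s$ and $t$, and all $A\in\cA_X$, $B\in\cA_Y$.
\end{assumption}

The second sentence only names the velocity, since such numbers exist by \eqref{LRgen}. Assumption \ref{ass:phi} is in force from now on, and we set
\[
\lambda=\frac1{16}\min\Big(a,\frac\gamma v\Big),\qquad \mu=\frac\lambda{25},\qquad p=2\nu+2 .
\]
Constants $C$ may depend on $\kappa,\nu,F,a,v,C_{\rm LR},\gamma$, the norms of $\Phi$ and $\Phi'$, and the fixed functions $g$ and $w$. They do not depend on volumes or on $s$.

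By Duhamel's formula and the Lieb-Robinson bound \cite[Section 5.1]{BMNS}, the dynamics has a thermodynamic limit $\tau^{\Gamma,s}_t$, and
\begin{equation}\label{trunc}
\|\tau_t^{\Lambda,s}(A)-\tau_t^{Y_r\cap\Lambda,s}(A)\|\le C|Y|\|A\|e^{a(v|t|-r)},\qquad A\in\cA_Y,\ Y\subset\Lambda.
\end{equation}
Here, and for the rest of this section, $\Lambda$ is either a finite set or $\Gamma$. We use \eqref{trunc} for $|t|\le r/2v$ and \eqref{gauss1} for larger times. If $r\ge1$ and $\diam Y\le3r$, this gives
\begin{equation}\label{trunc2}
\int dt\,(1+|t|)\phi_r(t)\sup_{|u|\le|t|}\|\tau_u^{\Lambda,s}(A)-\tau_u^{Y_r\cap\Lambda,s}(A)\|\le Cr^{\nu+1}e^{-\lambda r}\|A\|.
\end{equation}

A \emph{gapped representation} is a representation of $\cA_\Lambda$ in which $\tau^{\Lambda,s}$ is implemented by a self-adjoint operator $H$, together with a $\gamma$-isolated spectral projection $P$ of $H$. The notation of Section \ref{sec:band} refers to such a pair. The examples we need are $H=H_\Lambda(s)$ in finite volume and the GNS Hamiltonian of a ground state. The operators constructed below are elements of $\cA_\Lambda$ and do not depend on the representation or on $P$.

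\subsection{Removing the diagonal part}

The next lemma replaces a local operator with a small off-diagonal part by a local operator of small norm. The point is that the error \eqref{compress} does not involve $\epsilon$ and can be made much smaller than $\epsilon$.

\begin{lemma}\label{lem:compress}
Let $r\ge1$, $\epsilon>0$, $Y\subset\Lambda$ with $\diam Y\le3r$, and $M=M^*\in\cA_Y$. There is a self-adjoint operator $\cC_{r,\epsilon}(M)\in\cA_{Y_r\cap\Lambda}$ with $\|\cC_{r,\epsilon}(M)\|\le Cr^p\epsilon$, such that
\begin{equation}\label{compress}
\big\|\big(\cC_{r,\epsilon}(M)-M\big)^\od\big\|\le Cr^pe^{-\lambda r}\|M\|
\end{equation}
in every gapped representation in which $\|M^\od\|\le\epsilon$.
\end{lemma}

\begin{proof}
Fix $C_1$ so that $E=C_1r^\nu$ is an upper bound for $2\|H_{Y_r\cap\Lambda}(s)\|$, for all $r$, $Y$, $\Lambda$ and $s$ as in the statement. Put $\epsilon'=\|w\|_1\epsilon$ and define
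\begin{equation}\label{Cdef}
M_\xi=\int\phi_r(t)e^{-i\xi t}\,\tau_t^{Y_r\cap\Lambda,s}(M)\,dt,\qquad
\cC_{r,\epsilon}(M)=\frac1{2\pi\phi_r(0)}\int_{|\xi|\le E+\gamma}G_{\epsilon'}(M_\xi)\,d\xi .
\end{equation}
This operator lies in $\cA_{Y_r\cap\Lambda}$, and it is self-adjoint because $M_{-\xi}=M_\xi^*$. Since $1/\phi_r(0)\le Cr^{1/2}$, Lemma \ref{lem:key}(1) bounds its norm by $Cr^{\nu+1/2}\epsilon$.

Fourier inversion gives $\int M_\xi\,d\xi=2\pi\phi_r(0)M$. The integrand defining $M_\xi$ is entire in $t$, and $\|\tau_{t+iy}^{Y_r\cap\Lambda,s}(M)\|\le e^{E|y|}\|M\|$. For $|\xi|\ge E$ we shift the contour to $y=-2r\operatorname{sgn}(\xi)(|\xi|-E)/\gamma v$ and find $\|M_\xi\|\le\hat\phi_r(|\xi|-E)\|M\|$. As $\int\hat\phi_r=2\pi\phi_r(0)$, the Gaussian tail bound yields
\begin{equation}\label{inversion}
\Big\|M-\frac1{2\pi\phi_r(0)}\int_{|\xi|\le E+\gamma}M_\xi\,d\xi\Big\|\le e^{-\gamma r/v}\|M\|.
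\end{equation}

Now take a gapped representation in which $\|M^\od\|\le\epsilon$, and compare $M_\xi$ with
\[
N_\xi=\int(w*\phi_r)(t)e^{-i\xi t}\,\tau_t^{\Lambda,s}(M)\,dt .
\]
This operator has frequencies in $[\xi-\gamma/3,\xi+\gamma/3]$, and $\|N_\xi^\od\|\le\|w*\phi_r\|_1\|M^\od\|\le\epsilon'$. Hence $G_{\epsilon'}(N_\xi)^\od=N_\xi^\od$ by Lemma \ref{lem:key}(2). Using Lemma \ref{lem:key}(1), and then \eqref{gauss1} and \eqref{trunc2}, we obtain
\[
\big\|\big(G_{\epsilon'}(M_\xi)-M_\xi\big)^\od\big\|\le C\|M_\xi-N_\xi\|\le Cr^{\nu+1}e^{-\lambda r}\|M\|.
\]
Integrating over $|\xi|\le E+\gamma$ and using \eqref{inversion} proves \eqref{compress}.
\end{proof}

\subsection{An exponentially localized generator}

Let $j_*$ be a large integer, to be fixed in the next proof. For a finite non-empty set $X$, let $j_X$ be the least $j\ge j_*$ with $2^j\ge\diam X$, and put $X^{(j)}=X_{2^{j+1}}$.

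\begin{thm}\label{thm:local}
For every finite $X\subset\Lambda$ and $V=V^*\in\cA_X$ there are self-adjoint operators $L_j=L_j^{\Lambda,s}(X,V)\in\cA_{X^{(j)}\cap\Lambda}$, $j\ge j_X$, with the following properties.
\begin{enumerate}
\item $\|L_j\|\le C\|V\|\exp(\lambda\diam X-\lambda2^j/4)$.
\item The sum $K(V)=\sum_jL_j$ satisfies $[K(V),P]=[D(V),P]$ in every gapped representation.
\item $L_j$ is continuous in $(s,V)$, and it is independent of $\Lambda$ as long as $\Lambda\supset X^{(j)}$.
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to treat $\|V\|=1$. In general we put $L_j(V)=\|V\|L_j(V/\|V\|)$ and $L_j(0)=0$, and continuity at $V=0$ follows from (1). Let $r_j=2^j$ and $\epsilon_j=e^{-2\lambda r_j/3}$. For $j\ge j_X$ define
\[
D_j=\int dt\,\phi_{r_j}(t)\int_0^tdu\,\tau_u^{X_{r_j}\cap\Lambda,s}(V)\ \in\ \cA_{X_{r_j}\cap\Lambda}.
\]
Then $\|D_j\|\le Cr_j$. By \eqref{gauss2} and \eqref{trunc2}, in every gapped representation
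\begin{equation}\label{Dj}
\|(D_j-D(V))^\od\|\le Cr_j^pe^{-\lambda r_j}.
\end{equation}
Set $L_{j_X}=S_{j_X}=D_{j_X}$ and, for $j>j_X$,
\begin{equation}\label{recursion}
M_j=D_j-S_{j-1},\qquad L_j=\cC_{r_j,2\epsilon_{j-1}}(M_j),\qquad S_j=S_{j-1}+L_j .
\end{equation}
Here Lemma \ref{lem:compress} is applied with $Y=X_{r_j}\cap\Lambda$, which has diameter at most $3r_j$. This is allowed: if $S_{j-1}$ is supported in $X^{(j-1)}\cap\Lambda=Y$, then so is $M_j$, and then $L_j$ and $S_j$ are supported in $X^{(j)}\cap\Lambda$. Property (3) is evident from \eqref{Cdef} and \eqref{recursion}.

For $j>j_X$ and $j_*$ large, Lemma \ref{lem:compress} gives
\[
\|L_j\|\le Cr_j^pe^{-\lambda r_j/3}\le e^{-\lambda r_j/4}.
\]
In particular $\|M_j\|\le Cr_j$, with $C$ independent of $j_*$.

We claim that, for $j_*$ large, $\|(S_j-D(V))^\od\|\le\epsilon_j$ in every gapped representation. By \eqref{Dj} we may assume that $\|(D_j-D(V))^\od\|\le\epsilon_j$ for all $j\ge j_X$, which includes the claim for $j=j_X$. If the claim holds for $j-1$, then $\|M_j^\od\|\le\epsilon_j+\epsilon_{j-1}\le2\epsilon_{j-1}$, so \eqref{compress} applies to $M_j$. From
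\[
S_j-D(V)=(L_j-M_j)+(D_j-D(V))
\]
we get $\|(S_j-D(V))^\od\|\le Cr_j^{p+1}e^{-\lambda r_j}$. This is at most $\epsilon_j$ for all $j\ge j_*$ once $j_*$ is large. We fix such a $j_*$. The claim follows by induction, and letting $j\to\infty$ proves (2).

It remains to check (1) for $j=j_X$. In that case $r_j\le2^{j_*}+2\diam X$, and hence
\[
\|L_j\|\le Cr_j\le Ce^{\lambda r_j/2}e^{-\lambda r_j/4}\le Ce^{\lambda\diam X}e^{-\lambda r_j/4}.\qedhere
\]
\end{proof}

\section{The spectral flow and exponential locality}\label{sec:flow}

We apply Theorem \ref{thm:local} to each term of $\Phi'(s)$ and collect the resulting operators according to their supports:
\begin{equation}\label{Psi}
\Psi_\Lambda(Z,s)=\sum_{X\subset\Lambda}\ \sum_{j\ge j_X:\ X^{(j)}\cap\Lambda=Z}L_j^{\Lambda,s}\big(X,\Phi'(X,s)\big).
\end{equation}
We write $\Psi=\Psi_\Gamma$. For every $\Lambda$ and $s$, the term with index $(X,j)$ is bounded in norm by
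\[
m(X,j)=C\sup_s\|\Phi'(X,s)\|\exp(\lambda\diam X-\lambda2^j/4).
\]

\begin{lemma}\label{lem:norm}
For all $x,y\in\Gamma$,
\[
\sum_{(X,j):\ x,y\in X^{(j)}}m(X,j)\le CF_\mu(d(x,y)).
\]
In particular, each $\Psi_\Lambda(Z,s)$ is continuous in $s$, and $\|\Psi_\Lambda\|_\mu\le C$ uniformly in $\Lambda$.
\end{lemma}

\begin{proof}
A finite set $X$ containing $z$ also contains a point $z'$ with $\diam X\le2d(z,z')$. Since $2\lambda\le a$, it follows that
\begin{equation}\label{diamnorm}
\sum_{X\ni z}\sup_s\|\Phi'(X,s)\|e^{\lambda\diam X}\le\sum_{z'}e^{ad(z,z')}F_a(d(z,z'))\|\Phi'\|_a\le\|F\|\|\Phi'\|_a .
\end{equation}
If $j\ge j_X$ and $x,y\in X^{(j)}$, then $X$ meets $b_{2^{j+1}}(x)$ and $d(x,y)\le5\cdot2^j$. The sum in the lemma is therefore at most
\[
C\sum_{j:\ 5\cdot2^j\ge d(x,y)}2^{j\nu}e^{-\lambda2^j/4}\le Ce^{-\lambda d(x,y)/24}\sum_{j\ge0}2^{j\nu}e^{-\lambda2^j/24}.
\]
This is at most $CF_\mu(d(x,y))$, because $\mu<\lambda/24$ and $F$ decays more slowly than any exponential.
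\end{proof}

For finite $\Lambda$, let $K_\Lambda(s)=\sum_{Z\subset\Lambda}\Psi_\Lambda(Z,s)$, and define the flow by
\[
U_\Lambda'(s)=iK_\Lambda(s)U_\Lambda(s),\qquad U_\Lambda(0)=1,\qquad \alpha_s^\Lambda(A)=U_\Lambda(s)^*AU_\Lambda(s).
\]

\begin{thm}\label{thm:finite}
Let $\Lambda$ be finite. Every continuous family $P(s)$ of $\gamma$-isolated spectral projections of $H_\Lambda(s)$ satisfies
\[
P(s)=U_\Lambda(s)P(0)U_\Lambda(s)^*.
\]
Moreover, for $A\in\cA_X$ and $B\in\cA_Y$,
\begin{equation}\label{LRflow}
\|[\alpha_s^\Lambda(A),B]\|\le C\|A\|\|B\|\sum_{x\in X,\,y\in Y}F_\mu(d(x,y)),
\end{equation}
and the same bound holds for conjugation by $U_\Lambda(u)U_\Lambda(s)^*$, for all $u,s\in[0,1]$.
\end{thm}

\begin{proof}
Locally in $s$, $P(s)$ is a Riesz projection for a fixed contour, so it is continuously differentiable. Its derivative is off-diagonal. Take eigenvectors of $H_\Lambda(s)$ with eigenvalues $E_m\in\Sigma_2$ and $E_n\in\Sigma_1$. Differentiating $[H_\Lambda,P]=0$ gives $P'_{mn}=(H'_\Lambda)_{mn}/(E_n-E_m)$. Since $\hat w(E_m-E_n)=0$, \eqref{D} gives the same value for $iD(H_\Lambda')_{mn}$. Thus $P'=i[D(H'_\Lambda),P]$, as in \cite[Proposition 2.4]{BMNS}. By the linearity of $D$ and Theorem \ref{thm:local}(2),
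\[
P'(s)=i\sum_{X\subset\Lambda}[D(\Phi'(X,s)),P(s)]=i[K_\Lambda(s),P(s)].
\]
Hence $U_\Lambda(s)^*P(s)U_\Lambda(s)$ is constant. The commutator bounds follow from \eqref{LRgen} and Lemma \ref{lem:norm}.
\end{proof}

For a perturbation confined to a fixed region we obtain the exponential form of \cite[Theorem 3.4]{BMNS}. Compared with \cite{DS}, the transformation is unitary and the bound does not depend on the rank of $P(s)$.

\begin{cor}\label{cor:lppl}
Suppose that $\Phi'(Z,s)=0$ unless $Z\subset X$, where $X\subset\Lambda$ and $\Lambda$ is finite. For every $R>0$ there are unitaries $V_R(s)\in\cA_{X_R\cap\Lambda}$ such that $\|U_\Lambda(s)-V_R(s)\|\le C|X|e^{-\lambda R/8}$.
\end{cor}

\begin{proof}
Let $V_R(s)$ be generated by the terms of $K_\Lambda(s)$ with $2^{j+1}\le R$. By \eqref{diamnorm}, the remaining terms have total norm at most $C|X|\sum_{2^j>R/2}e^{-\lambda2^j/4}\le C|X|e^{-\lambda R/8}$.
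\end{proof}

\section{The thermodynamic limit and gapped quantum phases}\label{sec:limit}

\subsection{Convergence of the flow}

The argument follows \cite[Theorem 5.2]{BMNS}. It is shorter here because each term of the generator is eventually independent of the volume. Write $\delta_s^\Psi(B)=i\sum_Z[\Psi(Z,s),B]$ whenever the sum converges absolutely.

\begin{thm}\label{thm:limit}
There is a strongly continuous family of automorphisms $\alpha_s$ of $\cA_\Gamma$ such that, for finite $Y\subset\Lambda$ and $A\in\cA_Y$,
\begin{equation}\label{conv}
\|\alpha_s^{\pm1}(A)-(\alpha_s^\Lambda)^{\pm1}(A)\|\le C|Y|\|A\|e^{-\mu d(Y,\Gamma\setminus\Lambda)}.
\end{equation}
It is generated by $\Psi$, in the sense that for local $A$, with derivatives taken in norm,
\begin{equation}\label{ode}
\frac d{ds}\alpha_s(A)=-\alpha_s(\delta_s^\Psi(A)),\qquad \frac d{ds}\alpha_s^{-1}(A)=\delta_s^\Psi(\alpha_s^{-1}(A)).
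\end{equation}
\end{thm}

\begin{proof}
Let $\Lambda\subset\Lambda'$ be finite. By Duhamel's formula,
\[
\|(\alpha_s^{\Lambda'})^{\pm1}(A)-(\alpha_s^\Lambda)^{\pm1}(A)\|\le\int_0^s\|[K_{\Lambda'}(u)-K_\Lambda(u),A_u]\|\,du,
\]
where $A_u$ is $A$ conjugated by $U_\Lambda(u)U_\Lambda(s)^*$ for the upper sign and by $U_\Lambda(u)$ for the lower sign. The terms with $X^{(j)}\subset\Lambda$ cancel, by Theorem \ref{thm:local}(3). By \eqref{LRflow} and Lemma \ref{lem:norm}, the others contribute at most
\[
C\|A\|\sum_{X^{(j)}\not\subset\Lambda}m(X,j)\sum_{y\in Y,\,z\in X^{(j)}}F_\mu(d(y,z))
\le C\|A\|\sum_{y\in Y}\sum_{x\notin\Lambda}\sum_{z}F_\mu(d(y,z))F_\mu(d(z,x)).
\]
The convolution inequality bounds this by the right side of \eqref{conv}. So the flows and their inverses converge strongly as $\Lambda\uparrow\Gamma$, uniformly in $s$, and the limits are mutually inverse automorphisms.

To obtain \eqref{ode}, pass to the limit in the integrated finite-volume equations. The term with index $(X,j)$ converges and is dominated by the summable quantity $C\|A\|m(X,j)\sum_{y\in Y,z\in X^{(j)}}F_\mu(d(y,z))$. The same domination shows that the limiting integrands are continuous.
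\end{proof}

\subsection{Automorphic equivalence with exponential decay}

Let $\Lambda_n$ be any increasing sequence of finite sets that exhausts $\Gamma$. For each $n$, let $P_n(s)$ be a continuous family of non-zero $\gamma$-isolated spectral projections of $H_{\Lambda_n}(s)$. This covers the case considered in \cite{BMNS}, where $P_n(s)$ belongs to a smoothly varying interval separated by $\gamma$ from the other eigenvalues. Let $\cS_n(s)$ be the set of states $\omega$ on $\cA_{\Lambda_n}$ with $\omega(P_n(s))=1$. Let $\cS(s)$ be the set of weak-$*$ limit points of sequences $\omega_n\in\cS_n(s)$.

\begin{thm}\label{thm:main}
Under Assumption \ref{ass:phi}, for all $s\in[0,1]$,
\[
\cS(s)=\cS(0)\circ\alpha_s .
\]
The automorphisms $\alpha_s$ are generated by an interaction $\Psi(s)$ with
\[
\|\Psi\|_\mu<\infty,\qquad \mu=\frac1{400}\min\Big(a,\frac\gamma v\Big),
\]
and they satisfy the Lieb-Robinson bound \eqref{LRflow}. They do not depend on the choice of $\Lambda_n$ and $P_n(s)$. If $T$ is an isometry of $\Gamma$ onto itself and $\beta$ is an automorphism with $\beta(\cA_X)=\cA_{TX}$ and $\beta(\Phi(X,s))=\Phi(TX,s)$ for all $X$ and $s$, then $\beta$ commutes with $\alpha_s$.
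\end{thm}

\begin{proof}
Theorem \ref{thm:finite} gives $\cS_n(s)=\cS_n(0)\circ\alpha_s^{\Lambda_n}$. If $\omega_n\to\omega$ along a subsequence, then \eqref{conv} implies $\omega_n\circ(\alpha_s^{\Lambda_n})^{\pm1}\to\omega\circ\alpha_s^{\pm1}$ along that subsequence. The two signs give the two inclusions. The bound on $\Psi$ is Lemma \ref{lem:norm}, and \eqref{LRflow} passes to the limit. Finally, the formulas \eqref{Cdef}, \eqref{recursion} and \eqref{Psi} are covariant under $\beta$. Hence $\beta\circ\alpha_s^\Lambda=\alpha_s^{T\Lambda}\circ\beta$, and we let $\Lambda\uparrow\Gamma$.
\end{proof}

\subsection{Optimality of the decay rate}

The next proposition shows that neither entry of the minimum in \eqref{mu} can be improved by more than a constant factor. We take $\Gamma=\bZ$, $F(r)=(1+r)^{-2}$ and $\Lambda_n=[-n,n]$. In both examples $P_n(s)$ projects onto a unique ground state and $\cS(s)$ consists of one state $\omega_s$. Call $b>0$ \emph{admissible} if $\omega_1=\omega_0\circ\beta$, where $\beta$ is the time-one evolution of some continuous time-dependent interaction with finite norm $\|\cdot\|_b$.

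\begin{prop}\label{prop:optimal}
\begin{enumerate}
\item There is a number $v$ with the following property. For every $\gamma\in(0,1]$ there is a nearest-neighbor path with gap $\gamma$, satisfying Assumption \ref{ass:phi} with $a=1$ and this $v$, for which no $b>4\gamma$ is admissible.
\item For every $a>0$ there is a path with gap $1$, satisfying Assumption \ref{ass:phi} with this $a$ and every $v>0$, for which no $b>2a$ is admissible.
\end{enumerate}
\end{prop}

\begin{proof}
In both examples $\omega_0$ is a product state. If $b$ is admissible and $A$ is a one-site observable, then the proof of \eqref{conv} shows that $\beta(A)$ lies within $O(e^{-bR})$ of an observable supported at distance at most $R$ from that site. Truncated correlations of $\omega_1$ between two sites at distance $r$ are therefore $O(e^{-br/2})$.

(1) Take the Ising chain $H(s)=-\sum_x\sigma^3_x-sq\sum_x\sigma^1_x\sigma^1_{x+1}$ with $q=1-\gamma/2$. The norms of this interaction are bounded independently of $\gamma$, so one $v$ serves for all $\gamma$. We use its free-fermion solution \cite{LSM,Pf}. The one-particle energies in $\Lambda_n$ are twice the singular values of $1-sqS$, where $S$ is the truncated shift, so they are at least $\gamma$. In the limiting state at $s=1$,
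\[
\omega_1(\sigma_0^3\sigma_r^3)-\omega_1(\sigma_0^3)\omega_1(\sigma_r^3)=-c_rc_{-r},\qquad c_r=\frac1{2\pi}\int_0^{2\pi}e^{irk}\frac{1-qe^{ik}}{|1-qe^{ik}|}\,dk .
\]
Contracting the unit circle onto the branch cut $[0,q]$ gives, for $r\ge1$,
\[
c_{\pm r}=\pm\frac1\pi\int_0^qx^{r-1}\Big(\frac{x(1-qx)}{q-x}\Big)^{\pm1/2}dx .
\]
Hence $|c_rc_{-r}|^{1/r}\to q^2$, and $b\le4\ln(1/q)\le4\gamma$.

(2) Take $H(s)=-\sum_x\sigma_x^3-s\sum_{n\ge1}J_n\sigma^1_{-n}\sigma^1_n$ with $J_n=F_a(2n)\le1$. The system consists of the site $0$ and independent pairs, with gaps $(4+s^2J_n^2)^{1/2}-sJ_n\ge1$. For disjoint $X$ and $Y$, deleting the couplings between $X$ and $Y$ makes the commutator in Assumption \ref{ass:phi} vanish. That commutator is thus at most $4|t|\|A\|\|B\|\sum_{x\in X,y\in Y}F_a(d(x,y))$, so every $v>0$ is allowed. The truncated correlation of $\sigma^1_{-n}$ and $\sigma^1_n$ in $\omega_1$ equals $J_n(4+J_n^2)^{-1/2}$, which forces $b\le2a$.
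\end{proof}

\section{Phases defined by a gap in the bulk}\label{sec:bulk}

We now drop all spectral assumptions in finite volume. Write $\tau^s=\tau^{\Gamma,s}$, and let $\delta_s$ be its generator. A state $\omega$ on $\cA_\Gamma$ is a \emph{gapped ground state} of $\Phi(s)$, with gap $\gamma$, if
\begin{equation}\label{bulkgap}
-i\omega(A^*\delta_s(A))\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big),\qquad A\in\cA_{\rm loc}.
\end{equation}
Such states are also called locally unique. Equivalently, $\omega$ is invariant and its GNS Hamiltonian, normalized by $H\Omega=0$, satisfies $H\ge\gamma(1-\proj\Omega)$; see \cite[Section 3]{Na}. Then $P=\proj\Omega$ defines a gapped representation, and
\begin{equation}\label{eigen}
\tau^s_f(A)\Omega=\hat f(H)A\Omega=\omega(A)\Omega\qquad\text{for $f=w$ and $f=w*\phi_r$}.
\end{equation}

\subsection{A criterion for transport by the flow}

Fix a site $o$ and write $b_R=b_R(o)$. For a family of states $\omega_s$, let $\Delta_R(s,t)\in[0,2]$ be the norm of the restriction of $\omega_s-\omega_t$ to $\cA_{b_R}$.

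\begin{thm}\label{thm:bulk}
Let Assumption \ref{ass:phi} hold, and for each $s\in[0,1]$ let $\omega_s$ be a gapped ground state of $\Phi(s)$ with gap $\gamma$. Then $\omega_s=\omega_0\circ\alpha_s$ for all $s$ if and only if
\begin{equation}\label{criterion}
\limsup_{R\to\infty}\ \sup_{|s-t|\le e^{-\mu R}}\Delta_R(s,t)<2 .
\end{equation}
\end{thm}

The differentiability hypotheses of \cite{MO} and \cite{BTW} give $\Delta_R(s,t)\le Ce^{R^\eta}|s-t|$ for some $\eta<1$, so they imply \eqref{criterion}. Steps 2 and 3 of our proof follow the outline of those papers. The variance estimates in the next lemma take the place of differentiability.

\begin{lemma}\label{lem:var}
Let $\omega,\omega'$ be states on a matrix algebra with $\|\omega-\omega'\|\le\Delta$. For self-adjoint $N$ and real $m,m'$,
\begin{gather}
(1-\Delta/2)|m-m'|\le\omega((N-m)^2)^{1/2}+\omega'((N-m')^2)^{1/2},\label{var1}\\
|\omega(N)-\omega'(N)|^2\le\Delta\big(\omega(N^2)+\omega'(N^2)\big).\label{var2}
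\end{gather}
\end{lemma}

\begin{proof}
The distributions $\rho,\rho'$ of $N$ in the two states satisfy $\sum_x|\rho(x)-\rho'(x)|\le\Delta$, so $\min(\rho,\rho')$ has mass at least $1-\Delta/2$. Summing $|m-m'|\le|x-m|+|x-m'|$ against $\min(\rho,\rho')$ gives \eqref{var1}. The Cauchy-Schwarz inequality applied to $\sum_x|x||\rho(x)-\rho'(x)|$ gives \eqref{var2}.
\end{proof}

We also need some routine locality estimates. Let $\cA_\infty$ be the set of $B\in\cA_\Gamma$ for which all the norms $\|B\|_{(k)}=\|B\|+\sup_{R\ge1}R^k\dist(B,\cA_{b_R})$ are finite. Then
\begin{equation}\label{routine}
\|\tau_u^s(B)\|_{(k)}\le C_k(1+|u|)^k\|B\|_{(k)},\qquad \sum_X\sup_s\|[\Phi'(X,s),B]\|\le C\|B\|_{(\nu+2)}.
\end{equation}
For the first bound, when $R\ge\max(2,4v|u|)$, approximate $B$ in $\cA_{b_{R/2}}$ and apply \eqref{trunc} with $r=R/2$. For smaller $R$ use the trivial estimate. For the second, write $B=\sum_{R\ge1}B_R$ with $B_R\in\cA_{b_R}$ and $\|B_R\|\le CR^{-\nu-2}\|B\|_{(\nu+2)}$. The terms of $\Phi'$ that meet $b_R$ have total norm at most $CR^\nu$. The second bound holds in the same way for $\Phi$ and for the terms of \eqref{Psi}.

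Let $D^s$ denote the map $D$ for the dynamics $\tau^s$. By \eqref{routine}, $\tau^s_w$ and $D^s$ preserve $\cA_\infty$, and $\cA_\infty$ lies in the domain of each $\delta_s$. Together with Duhamel's formula, \eqref{routine} also gives
\begin{equation}\label{lip}
\|\tau_w^s(B)-\tau_w^t(B)\|\le C\|B\|_{(\nu+2)}|s-t|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
If $\omega_s=\omega_0\circ\alpha_s$, then \eqref{ode} gives $\Delta_R(s,t)\le CR^\nu|s-t|$ for $R\ge1$, and \eqref{criterion} follows. Conversely, assume \eqref{criterion}. Constants may now depend on the limit superior in \eqref{criterion}.

\emph{Step 1: a modulus of continuity.} Let $r$ be large and $|s-t|\le e^{-\lambda r}$. Since $\lambda\ge2\mu$, the distance $\Delta_{2r}(s,t)$ is bounded away from $2$. Let $Y=b_r$, take a self-adjoint $A\in\cA_Y$ with $\|A\|\le1$, and put
\[
J_s=\int\phi_r(u)\,\tau_u^{Y_r,s}(A)\,du\ \in\ \cA_{b_{2r}}.
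\]
By \eqref{gauss1}, \eqref{trunc2} and \eqref{eigen}, $\omega_s((J_s-\omega_s(A))^2)^{1/2}\le Cr^{\nu+1}e^{-\lambda r}$, and the same holds with $t$ in place of $s$. Duhamel's formula in the volume $Y_r$ gives $\|J_s-J_t\|\le Cr^{\nu+1}|s-t|$. Applying \eqref{var1} to $N=J_s$, with $m=\omega_s(A)$ and $m'=\omega_t(A)$, we conclude that $\Delta_r(s,t)\le Cr^{\nu+1}e^{-\lambda r}$. Dividing an arbitrary interval into pieces of length at most $e^{-\lambda r}$ yields
\begin{equation}\label{modulus}
\Delta_r(s,t)\le Cr^{\nu+1}\big(|s-t|+e^{-\lambda r}\big)
\end{equation}
for all $s,t$ and all large $r$. In particular $\omega_s$ is weak-$*$ continuous.

\emph{Step 2: the derivative.} Fix $s$ and a self-adjoint $B\in\cA_\infty$, and let $h=|t-s|\to0$. With $R=h^{-1/(2\nu+2)}$, \eqref{modulus} gives $\Delta_R(s,t)\to0$. Since $\tau_w^s(B)\in\cA_\infty$, for small $h$ there is a self-adjoint $N\in\cA_{b_R}$ within $h^2$ of $\tau_w^s(B)-\omega_s(B)$. Put $m=\omega_t(B)-\omega_s(B)$. By \eqref{eigen} and \eqref{lip},
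\[
\omega_s(N^2)^{1/2}\le h^2,\qquad \omega_t((N-m)^2)^{1/2}=O(h).
\]
Now \eqref{var1} gives $m=O(h)$, so that $\omega_t(N^2)=O(h^2)$. Then \eqref{var2} gives $\omega_t(N)=o(h)$, that is,
\[
\omega_t(\tau_w^s(B))=\omega_s(B)+o(h).
\]
We have $\tau_w^s(B)-B=\delta_s(D^s(B))$ and $\omega_t\circ\delta_t=0$. Therefore
\[
\omega_t(B)-\omega_s(B)=\omega_t\big((\delta_t-\delta_s)(D^s(B))\big)+o(h).
\]
By \eqref{routine}, dominated convergence and weak-$*$ continuity, $\omega_s(B)$ is differentiable, with derivative $i\sum_X\omega_s([\Phi'(X,s),D^s(B)])$. For each $V=\Phi'(X,s)$,
\[
\omega_s([V,D^s(B)])=-\omega_s([D^s(V),B])=-\omega_s([K(V),B]).
\]
The first equality holds because $\omega_s$ is invariant and $w$ is even. The second holds because $K(V)-D^s(V)$ commutes with $\proj\Omega$, by Theorem \ref{thm:local}(2). Summing over $X$ gives
\begin{equation}\label{derivative}
\frac d{ds}\omega_s(B)=-\omega_s(\delta_s^\Psi(B)),\qquad B\in\cA_\infty .
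\end{equation}

\emph{Step 3: integration.} For local $A$, put $B_s=\alpha_s^{-1}(A)$. This lies in $\cA_\infty$ by \eqref{conv}. We have
\[
\frac{\omega_t(B_t)-\omega_s(B_s)}{t-s}=\omega_t\Big(\frac{B_t-B_s}{t-s}\Big)+\frac{\omega_t(B_s)-\omega_s(B_s)}{t-s}.
\]
As $t\to s$, the right side tends to $0$ by \eqref{ode}, \eqref{derivative} and weak-$*$ continuity. Hence $\omega_s\circ\alpha_s^{-1}=\omega_0$.
\end{proof}

\subsection{A continuous path between different phases}

Call an automorphism $\beta$ \emph{quasi-local} if for every $k$ there is a constant $C_k$ such that
\[
\dist(\beta^{\pm1}(A),\cA_{X_r})\le C_k|X|\|A\|r^{-k}\qquad\text{for all finite $X$, $A\in\cA_X$ and $r\ge1$}.
\]
Our flow is quasi-local, and so is that of \cite{BMNS}. The following example shows that \eqref{criterion} cannot be omitted, and that $\mu$ cannot be replaced in it by an arbitrarily large number. We use the maximum metric on $\bZ^2$ and $F(r)=(1+r)^{-3}$.

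\begin{thm}\label{thm:example}
There is a translation invariant interaction $\Phi$ on $\bZ^2$, independent of $s$ and with $\|\Phi\|_a<\infty$ for all $a<\ln2$, that has gapped ground states $\omega_s$, $s\in[0,1]$, with gap $1$ and with the following properties.
\begin{enumerate}
\item $\Delta_R(s,t)\le CR^22^R|s-t|$ for $R\ge1$. In particular the path is weak-$*$ continuous.
\item $\omega_0$ is a pure product state, and $\omega_1\ne\omega_0\circ\beta$ for every quasi-local automorphism $\beta$.
\end{enumerate}
\end{thm}

The ground state itself will store the parameter, in redundant binary digits, in such a way that the number $2^ns$ can be read without error near row $n$. This number controls a front that comes in from infinity and leaves the toric code \cite{Ki} behind it.

\begin{proof}
Each site $x=(m,n)$ carries a register $\bC^8\otimes\bC^8$, whose factors we call the clock and the flag. It also carries two qubits, associated with the edges $\{x,x+e_1\}$ and $\{x,x-e_2\}$.

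\emph{Step 1: the registers.} Label the basis of $\bC^8$ by the integers modulo $8$. For $\theta=k+u$ with $k\in\bZ$ and $0\le u<1$, put
\[
\psi(\theta)=\cos(\pi u/2)|k\rangle+\sin(\pi u/2)|k+1\rangle .
\]
This is a Lipschitz, $8$-periodic unit vector. It is supported on the labels of integers at distance less than $1$ from $\theta$. Let $f_1(\theta)=\min(\theta,3)$. In $\omega_s$, the register at $(m,n)$ is in the state $\psi(2^ns)\otimes\psi(f_1(2^ns))$.

Let $k_j\in\{0,\dots,7\}$ be the basis label of the clock at $x+je_2$, regarded as a diagonal observable, and define
\[
\hat\theta_x=k_0+\sum_{j\ge0}2^{-j-1}[k_{j+1}-2k_j],
\]
where $[\,\cdot\,]$ is the representative modulo $8$ in $\{-3,\dots,4\}$. In the state $\omega_s$, with $\theta=2^ns$, every outcome has the form $k_j\equiv2^j\theta+\varepsilon_j$ with $|\varepsilon_j|<1$. Then $[k_{j+1}-2k_j]=\varepsilon_{j+1}-2\varepsilon_j$, the series telescopes, and $\hat\theta_x\equiv\theta$ modulo $8$ with certainty.

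Now let $f$ be a Lipschitz function on $[0,\infty)$ that is constant on $[4,\infty)$. Choose an $8$-periodic Lipschitz function $\tilde f$ equal to $f$ on $[0,6]$. Define the diagonal observable $f[x]$ to be $f(4)$ if the flag at $x-e_2$ has label $3$, and $\tilde f(\hat\theta_x)$ otherwise. In $\omega_s$ that flag is in the state $\psi(f_1(\theta/2))$. The label $3$ therefore implies $\theta>4$, and any other label implies $\theta<6$. So $f[x]=f(2^ns)$ with certainty. Both $\hat\theta_x$ and $f[x]$ involve only the column of $x$.

Let $1-h_x$ be the projection of the register at $x$ onto $\psi(\hat\theta_{x+e_1})\otimes\psi(f_1[x+e_1])$, controlled by the diagonal observables of the next column. In the GNS space of the register state, let $\pi_x$ be the projection onto the reference vector at $x$. Let $Q_{>m}$ be the product of the $\pi_x$ over all columns to the right of column $m$, and let $Q$ be the product over all sites. For $x$ in column $m$ we have $h_xQ_{>m}=(1-\pi_x)Q_{>m}$. This operator is self-adjoint, so $h_x$ commutes with $Q_{>m}$, and $h_x\ge(1-\pi_x)Q_{>m}$. Summing over $x$ gives, as quadratic forms,
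\begin{equation}\label{registergap}
\sum_xh_x\ge\sum_{m\in\bZ}(Q_{>m}-Q_{>m-1})=1-Q .
\end{equation}
Here we used that $Q_{>m}$ tends strongly to $1$ as $m\to\infty$ and to $Q$ as $m\to-\infty$.

\emph{Step 2: the qubits.} Let $\mathsf X_e,\mathsf Z_e$ be the Pauli matrices on the edge $e$. Let $\mathsf A_x=\prod_{e\ni x}\mathsf X_e$ and $\mathsf B_\square=\prod_{e\in\square}\mathsf Z_e$ be the star and plaquette operators. Define
\[
T_x(\vartheta)=\cos\vartheta\;\mathsf Z_{\{x,x-e_2\}}+\sin\vartheta\;\mathsf A_x,\qquad f_2(\theta)=\tfrac\pi2\min(1,\max(0,\theta-1)),
\]
and put $\vartheta_x=f_2(2^ns)$ for $x=(m,n)$. Then $T_x(\vartheta)^2=1$, and
\begin{equation}\label{front}
\vartheta_x=\pi/2\quad\text{or}\quad\vartheta_{x-e_2}=0\qquad\text{for every }x .
\end{equation}
By \eqref{front}, the operators $T_x(\vartheta_x)$ and $\mathsf B_\square$ all commute. In $\omega_s$, the qubits are in the state $\varphi_s$ obtained as the limit, for $W\uparrow\bZ^2$, of the unit vectors
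\[
\prod_{x\in W}\big(\cos(\vartheta_x/2)+\sin(\vartheta_x/2)\mathsf A_x\big)|0\rangle ,
\]
where $|0\rangle$ has all $\mathsf Z_e=1$. A Pauli product that anticommutes with some $\mathsf B_\square$ has expectation zero. Up to a phase, every other Pauli product is a finite product of operators $\mathsf A_x$ and $\mathsf Z_e$. Its expectation is found by substituting
\begin{equation}\label{dual}
\mathsf A_x\mapsto\sigma^1_x,\qquad \mathsf Z_{\{x,y\}}\mapsto\sigma^3_x\sigma^3_y,
\end{equation}
and evaluating in the product state $\bigotimes_x(\cos(\vartheta_x/2)|{\uparrow}\rangle+\sin(\vartheta_x/2)|{\downarrow}\rangle)$ of auxiliary spins on the vertices. The expectation of an observable in $b_R$ is thus independent of $W$ once $W\supset b_{R+2}$. So the restriction of $\omega_s$ to $b_R$ is determined by $O(R^2)$ angles, each with Lipschitz constant $O(2^R)$ in $s$. This proves (1). By \eqref{front} and \eqref{dual}, all $T_x(\vartheta_x)$ and $\mathsf B_\square$ equal $1$ in $\varphi_s$.

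Conversely, let $\chi$ be a vector in the GNS space of $\varphi_s$ that is fixed by all these operators. Being fixed by the $\mathsf B_\square$, it lies in the cyclic subspace of the algebra generated by the $\mathsf A_x$ and $\mathsf Z_e$. By \eqref{dual}, that subspace embeds isometrically in the GNS space of the auxiliary product state. If $\vartheta_x=0$, the angles at all sites below $x$ vanish as well, and so $\sigma^3_x\chi=\sigma^3_{x-ke_2}\chi$ for all $k\ge1$. Letting $k\to\infty$ gives $\sigma_x^3\chi=\chi$. Using \eqref{front} again, we find $(\cos\vartheta_x\,\sigma_x^3+\sin\vartheta_x\,\sigma^1_x)\chi=\chi$ for every $x$. Hence $\chi$ is a multiple of the cyclic vector $\Omega'$ of $\varphi_s$. A sum of commuting projections is at least $1$ on the complement of its kernel, so
\begin{equation}\label{qubitgap}
\sum_x\tfrac12(1-T_x(\vartheta_x))+\sum_\square\tfrac12(1-\mathsf B_\square)\ge1-\proj{\Omega'} .
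\end{equation}

\emph{Step 3: the interaction.} The Hamiltonian is
\[
H=\sum_xh_x+\sum_x\tfrac12\big(1-T_x(f_2[x])\big)+\sum_\square\tfrac12(1-\mathsf B_\square).
\]
It is translation invariant and does not involve $s$. Truncating the series for $\hat\theta$ after $J$ terms changes each summand by $O(2^{-J})$ in norm. Telescoping in $J$ therefore represents $H$ by an interaction with $\|\Phi\|_a<\infty$ for all $a<\ln2$. Every summand of $H$ is a projection that annihilates the cyclic vector $\Omega$ of $\omega_s$. The summands of the last two sums commute with $Q$, and on its range they reduce to those of \eqref{qubitgap}. With \eqref{registergap} we obtain, as forms on $\cA_{\rm loc}\Omega$,
\[
H\ge(1-Q)+Q\otimes(1-\proj{\Omega'})=1-\proj\Omega .
\]
This is \eqref{bulkgap} with $\gamma=1$.

\emph{Step 4: the end points.} All angles vanish at $s=0$, so $\omega_0$ is a pure product state. Let $\Pi_x$ be the rank-one projection at $x$ with $\omega_0(\Pi_x)=1$. In $\omega_1$ we have $\mathsf A_x=1$ on all rows $n\ge1$. Suppose that $\omega_1=\omega_0\circ\beta$ with $\beta$ quasi-local. We derive a contradiction by a variant of the known arguments that the toric code is long-range entangled \cite{BHV,NO}.

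For large $\ell$, let $\mathsf W$ be the product of the $\mathsf Z_e$ along the segment from $y_1=(0,4\ell)$ to $y_2=(2\ell,4\ell)$. Let $\mathsf C=\prod_{x\in b_\ell(y_1)}\mathsf A_x$, which acts only on the edges leaving $b_\ell(y_1)$. These two operators anticommute. With $\omega'=\omega_1(\mathsf W\,\cdot\,\mathsf W)$, we thus have $\omega_1(\mathsf C)=1$ and $\omega'(\mathsf C)=-1$.

Let $Y$ be the $\ell/2$-neighborhood of the support of $\mathsf C$. For $x\in Y$, the string $\mathsf W$ can be rerouted around $b_{\ell/4}(x)$ by multiplying it by plaquette operators. Hence $\omega'=\omega_1$ on that ball, and quasi-locality gives $\omega'(\beta^{-1}(\Pi_x))=1-O(\ell^{-3})$. Since $|Y|=O(\ell^2)$, the state $\omega'\circ\beta^{-1}$ gives weight $1-O(\ell^{-1})$ to $\prod_{x\in Y}\Pi_x$. It is therefore within $o(1)$ of $\omega_0$ on $\cA_Y$. As $\dist(\beta(\mathsf C),\cA_Y)\to0$, we get
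\[
-1=\omega'\circ\beta^{-1}(\beta(\mathsf C))=\omega_0(\beta(\mathsf C))+o(1)=1+o(1),
\]
which is impossible.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:bulk} show that exponential locality is retained when a gapped path of Hamiltonians is converted into a path of automorphisms. Three questions remain open. We have not determined the best numerical factor in \eqref{mu}. Our estimates concern the diameter of the supports, and we do not know whether, for finite-range $\Phi$ in two or more dimensions, the generator can be made to decay exponentially in their volume. Finally, the interaction in Theorem \ref{thm:example} has infinite range and a continuum of gapped ground states. The example does not decide whether weak-$*$ continuity suffices for finite-range interactions, or when each $\Phi(s)$ has only one ground state, as in \cite{MO}.

\end{document}
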